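\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\bp}{\mathbf p}
\newcommand{\Area}{\operatorname{Area}}
\def\<{\langle}
\def\>{\rangle}

\begin{document}

\title[Andrews--Curtis moves and the smooth 4-sphere]
{Andrews--Curtis complexity and the unrecognisability of the smooth 4-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bridson converted the word problem of a seed group into a lower bound, a tower of exponentials of logarithmic height, on the length of Andrews--Curtis trivialisations. We replace the free group underlying a presentation by a free product of groups of twist-spun trefoils. A trivialisation still certifies that the associated 4-manifold is the standard sphere. In this setting we construct a seed with unsolvable word problem, so that the length of trivialisations has no recursive bound.

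It follows that no algorithm recognises the standard smooth 4-sphere, or the trivial 2-knot in it. For ordinary presentations, we raise the height of Bridson's tower from logarithmic to linear by letting the rank grow.
\end{abstract}

\maketitle

\section{Introduction}

A balanced presentation of the trivial group determines a homotopy 4-sphere, and an Andrews--Curtis trivialisation of the presentation proves that this sphere is standard \cite{AC}. Such proofs can be extremely long. Put $\Delta(0)=2$ and $\Delta(j+1)=2^{\Delta(j)}$. Bridson \cite{Br} constructed AC-trivialisable presentations of length $O(n)$ that need at least $\Delta(\lfloor\log_2 n\rfloor)$ moves. Lishak \cite{Li} independently found similar examples with two generators, and Lishak and Nabutovsky \cite{LN} obtained bounds of the same type for triangulations of $S^4$. Bridson's method feeds the word problem of a \emph{seed group} into a family of balanced presentations. He observed \cite[Remark 3.3]{Br} that a seed with unsolvable word problem would make three problems undecidable: triviality of balanced presentations, AC-trivialisability, and recognition of the 4-sphere.

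Macmanus and Vankov \cite{MV} have recently settled the first problem by a different route. They deduce that $S^4$ cannot be recognised up to homeomorphism. They also deduce that no recursive number of moves suffices to trivialise all balanced presentations of the trivial group. It is not known, however, whether their presentations can be trivialised at all, or whether their homotopy spheres are standard, and they record the smooth recognition of $S^4$ as open. The line of work on smoothly unrecognisable manifolds that descends from Markov \cite{Ma} (see \cite{BHP}, \cite{KLR}) has reached $S^2\times S^2$ \cite[Corollary F]{MV}. Spheres of dimension at least $5$ are unrecognisable by a theorem of Novikov \cite{VKF}.

We begin with the consequence of our work that is easiest to state. Triangulations are always combinatorial, and we use freely the equivalence of the PL and smooth categories in dimension $4$.

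\begin{thmA}\label{t:sphere}
There is a computable sequence of triangulated homology $4$-spheres $\Sigma_n$ such that each $\Sigma_n$ is either diffeomorphic to $S^4$ or has infinite fundamental group, and no algorithm decides which. Consequently:
\begin{enumerate}
\item no closed connected smooth $4$-manifold, and in particular not the standard $S^4$, can be recognised up to diffeomorphism by an algorithm;
\item for every recursive function $f$ there are infinitely many triangulations $K$ of the standard $S^4$ that cannot be reduced to the boundary of the $5$-simplex by $f(|K|)$ Pachner moves, where $|K|$ is the number of simplices.
\end{enumerate}
\end{thmA}

We prove this by constructing a seed with unsolvable word problem. To make room for it we enlarge the notion of a presentation. Write $x^y=y^{-1}xy$ and $[x,y]=x^{-1}x^y$. The $p$-twist-spun trefoil is a 2-knot in $S^4$ with group
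\[
\cT_p=\<m,\sigma\mid \sigma=m^{-2}m^\sigma m,\ \ [m^p,\sigma]=1\>
\]
and meridian $m$. Note that $\cT_1=\<m\>\cong\Z$. For $\bp=(p_1,\dots,p_k)$ put
\[
\cF_\bp=\cT_{p_1}*\cdots*\cT_{p_k},
\]
and let $m_1,\dots,m_k$ be the meridians of the factors. A \emph{presentation over $\cF_\bp$} is a finite list $\cP$ of elements of $\cF_\bp$, given as words, and $|\cP|$ is the quotient by their normal closure. We call $\cP$ \emph{balanced} if it has $k$ entries. An \emph{AC-move} inverts an entry, multiplies it by another entry, or conjugates it by a generator or the inverse of one. We call $\cP$ \emph{AC-trivialisable} if such moves take it to $(m_1,\dots,m_k)$.

When every $p_i=1$, which we call the \emph{free case}, these are the usual notions. For every $\bp$, the group $\cF_\bp$ has solvable word problem, and an AC-trivialisable presentation describes the standard $S^4$ (Proposition \ref{p:surgery}).

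\begin{thmA}\label{t:AC}
There is a fixed $\bp$ for which AC-trivialisability of balanced presentations over $\cF_\bp$ is undecidable. The number of moves needed by the AC-trivialisable ones is not bounded by any recursive function of their length.
\end{thmA}

A \emph{seed} is a presentation $\cS$ over $\cF_\bp$ with $k-1$ entries, together with a choice of $\mu\in\{m_1,\dots,m_k\}$ for which $(\cS,\mu)$ is AC-trivialisable. Given a word $w$, and using hats for a second copy of everything, we form the balanced presentation
\[
\cP_w=\big(\cS,\ \hat\cS,\ w^{\hat\mu}(w\mu)^{-1},\ \hat w^{\mu}(\hat w\hat\mu)^{-1}\big)
\]
over $\cF_\bp*\hat\cF_\bp$. This is a slight variant of the twisted double in \cite{Br}, and the next statement adapts the qualitative part of the Main Theorem there.

\begin{thmA}\label{t:double}
Let $(\cS,\mu)$ be a seed and $G=|\cS|$. The group $|\cP_w|$ is perfect for every word $w$.
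\begin{enumerate}
\item If $w=1$ in $G$, then $\cP_w$ is AC-trivialisable.
\item If $w$ and $\mu$ generate a free subgroup of rank $2$ in $G$, then $G$ embeds in $|\cP_w|$.
\end{enumerate}
\end{thmA}

The substance of the paper is the construction of the seed.

\begin{thmA}\label{t:seed}
There are a seed $(\cS,\mu)$ and a computable sequence of words $w_n$ such that, in $|\cS|$, either $w_n=1$ or $\<w_n,\mu\>$ is free of rank $2$, and no algorithm decides which.
\end{thmA}

The difficulty is that the classical groups with unsolvable word problem have many more relations than generators, and a seed has none to spare. We impose a single relation $as=usu^{-1}$, in which $s$ is the involution of a factor $\cT_3$. Once that factor is killed the relation reads $a=1$, whatever $u$ may be, so we have complete freedom in choosing $u$. While $s$ survives, the relation forces $s$ to invert $a$. For suitable $u$ it then identifies a conjugate of a power of $a$ with the longitude of a trefoil, and from this we extract as many commutation relations as we need.

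Packing many relations into one word, and isolating them by means of finite symmetries, is also the principle of \cite{MV}, where the isolating device is credited to Q.~Ren. Our mechanism is different and our proofs use none of their results. The use of torsion in twist-spun knots to build unusual 2-knot groups goes back to Gonz\'alez-Acu\~na and Montesinos \cite{GM}.

Nabutovsky and Weinberger \cite{NW} proved that triviality of knots $S^n\subset S^{n+2}$ is undecidable for $n\ge3$; see also \cite{GGS}. Theorem \ref{t:seed} gives the case $n=2$.

\begin{corA}\label{c:knots}
There is a smooth $2$-knot in the standard $S^4$ whose group has unsolvable word problem. No algorithm decides whether a given smooth $2$-knot in the standard $S^4$ is trivial.
\end{corA}

We do not prove Theorem \ref{t:AC} in the free case, which remains open. There we obtain the following improvement of Bridson's bound, by a short argument from his own theorem. The length of a presentation is the sum of the lengths of its relators.

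\begin{thmA}\label{t:free}
Let $k,h$ be positive integers with $kh\ge3$. There is an ordinary AC-trivialisable presentation with $2k+2$ generators and length at most $(k+1)(12\cdot2^h-8)+24$ that needs at least $\Delta(kh-3)$ moves, even if stabilisation and conjugation by arbitrary words are allowed.
\end{thmA}

Thus length $n$ forces $\Delta(k\log_2n-O_k(1))$ moves in rank $2k+2$. Taking $h=1$, length $n\ge96$ forces $\Delta(\lfloor n/16\rfloor-6)$ moves if the rank is unrestricted.

\section{Trefoils, Moves and Surgeries}

\subsection{Trefoil pairs}
We call a pair $(m,\sigma)$ of elements of a group a \emph{trefoil pair} if $\sigma=m^{-2}bm$, where $b=m^\sigma$. Substituting this expression into $b=m^\sigma$ gives $mbm=bmb$. Conversely, if $mbm=bmb$ and $\sigma=m^{-2}bm$, then $m^\sigma=b$. So trefoil pairs correspond to homomorphisms from the trefoil group, in which $\eta=(mbm)^2$ is central. The \emph{longitude} of the pair is
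\[
\lambda(m,\sigma)=m^{-2}bm^2bm^{-2}=\eta m^{-6}.
\]
It commutes with $m$.

\begin{lemma}\label{l:pairs}
Let $(m,\sigma)$ be a trefoil pair.
\begin{enumerate}
\item If $x$ commutes with $m$ and $\sigma$, then $(mx,\sigma)$ is a trefoil pair with the same longitude.
\item If $x$ and $x^\sigma$ both commute with $m$, then $x$ commutes with $\sigma$.
\item If $r^2=1$ and $r$ inverts both $m$ and $m^\sigma$, then $\sigma r\sigma^{-1}r=\lambda(m,\sigma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The words in $m,b$ that express $\sigma$ and $\lambda$ have total exponent sum zero.

(2) The element $x^\sigma$ commutes with $m$ and with $m^\sigma$, hence with $\sigma$. So $x=x^\sigma$.

(3) We have $r\sigma^{-1}r=mbm^{-2}$. Multiply on the left by $\sigma=m^{-2}bm$.
\end{proof}

The kernel of the map $\cT_3\to\Z$ given by $m\mapsto1$, $\sigma\mapsto0$ has generators $\sigma_i=m^i\sigma m^{-i}$, for $i\in\Z/3$, and relations $\sigma_i\sigma_{i+2}=\sigma_{i+1}$. These present the quaternion group. Thus $\cT_3=Q_8\rtimes\<m\>$, and $\sigma^2$ is a central element of order $2$.

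\subsection{From presentations to 4-manifolds}
We need two facts about the $p$-twist spin of a classical knot $K$.

By Zeeman \cite{Ze}, its group is obtained from that of $K$ by making the $p$-th power of a meridian central. It is fibred, with fibre the punctured $p$-fold cyclic branched cover of $K$, and it is trivial when $p=1$. In particular $\cT_p$ is a semidirect product of a Seifert 3-manifold group with $\Z$, so $\cT_p$ and $\cF_\bp$ have solvable word problem.

By Gordon \cite{Go}, the Gluck twist of $S^4$ along a twist-spun knot is diffeomorphic to $S^4$.

Let $Y_p$ be the result of surgery on $S^4$ along the $p$-twist-spun trefoil. Then $\pi_1Y_p=\cT_p$ and $\chi(Y_p)=0$, and $Y_1=S^1\times S^3$. The core circle of the surgery represents $m$. Surgery along this circle gives back $S^4$ for one framing and gives the Gluck twist for the other \cite{Gl}. So it gives $S^4$ for both.

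Let $\cP$ be a presentation over $\cF_\bp$. Represent its entries by disjoint embedded circles in $Y_{p_1}\#\cdots\#Y_{p_k}$ and perform surgery along them, with any framings. We call the resulting closed orientable manifold a \emph{realisation} of $\cP$. Its fundamental group is $|\cP|$. If $\cP$ is balanced then its Euler characteristic is $2$, so it is a homology sphere whenever $|\cP|$ is perfect.

\begin{prop}\label{p:surgery}
Every realisation of an AC-trivialisable presentation is diffeomorphic to $S^4$.
\end{prop}

\begin{proof}
By general position, homotopic embeddings of a union of circles in a 4-manifold are ambient isotopic. So the set of diffeomorphism types of realisations depends only on the conjugacy classes of the entries, up to inversion.

Suppose that an entry $r_i$ is replaced by $r_ir_j$. Perform the surgery along $r_j$ first. In the resulting manifold the remaining circles for the two presentations are homotopic, hence isotopic. Thus the set of realisations is invariant under all AC-moves. Every realisation of $(m_1,\dots,m_k)$ is a connected sum of copies of $S^4$.
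\end{proof}

For fixed $\bp$, a triangulated realisation can be computed from $\cP$ (compare \cite{BHP}). One represents the entries by disjoint simple edge loops in a subdivision of a fixed triangulation. One then finds, by exhaustive search, PL homeomorphisms from their regular neighbourhoods to $S^1\times B^3$, and uses them to glue in copies of $B^2\times S^2$. All framings are allowed, so it does not matter which homeomorphisms the search returns.

\section{The Proof of Theorem \ref{t:double} and its Consequences}

We shall repeatedly use the fact that AC-moves can replace an entry by any element that is congruent to it modulo the normal closure of the other entries.

\subsection{Proof of Theorem \ref{t:double}}
The last two entries of $\cP_w$ are homologous to $\mu^{-1}$ and $\hat\mu^{-1}$. Since $(\cS,\mu)$ presents the trivial group, $|\cP_w|$ is perfect.

(1) If $w=1$ in $G$, the last two entries are congruent to $\mu^{-1}$ and $\hat\mu^{-1}$ modulo $\cS$ and $\hat\cS$. So AC-moves take $\cP_w$ to $(\cS,\hat\cS,\mu,\hat\mu)$, which is AC-trivialisable.

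(2) If $\<w,\mu\>$ is free of rank $2$, then
\begin{equation}\label{e:Gw}
G_w=\<G,t\mid w^t=w\mu\>
\end{equation}
is an HNN extension of $G$, and $\<\mu\>$ meets both associated subgroups trivially. By Britton's Lemma \cite[IV.2]{LS}, $\<\mu,t\>$ is free of rank $2$. The group $|\cP_w|$ is the amalgamated free product of $G_w$ and $\hat G_w$ in which $t=\hat\mu$ and $\mu=\hat t$, so it contains $G$.
\qed

\subsection{Theorem \ref{t:seed} implies Theorems \ref{t:sphere} and \ref{t:AC}}
Take the seed and the words of Theorem \ref{t:seed}, and compute a realisation $\Sigma_n$ of $\cP_{w_n}$. It is a homology sphere. If $w_n=1$, then $\cP_{w_n}$ is AC-trivialisable and $\Sigma_n\cong S^4$. Otherwise $\pi_1\Sigma_n=|\cP_{w_n}|$ is infinite. This proves the first assertion of each theorem.

For a closed connected 4-manifold $M$, Grushko's Theorem now shows that $M\#\Sigma_n\cong M$ if and only if $w_n=1$. This gives Theorem \ref{t:sphere}(1).

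Only finitely many Pachner moves apply to a given triangulation, and they preserve the PL type \cite{Pa}. A recursive bound on the number of moves needed, even with finitely many exceptions, would therefore let us recognise $S^4$ by a finite search. The same argument applies to AC-moves, because $\cF_\bp*\hat\cF_\bp$ has solvable word problem.
\qed

\subsection{Theorem \ref{t:seed} implies Corollary \ref{c:knots}}
Let $(\cS,\mu)$ be a seed and $Y$ a realisation of $\cS$. Surgery on $Y$ along $\mu$ gives $S^4$, by Proposition \ref{p:surgery}. The belt sphere of this surgery is a 2-knot with group $\pi_1Y=|\cS|$. This proves the first assertion.

Now adjoin a factor $\cT_1=\<t\>$ and put $\cS_w=(\cS,\,w^t(w\mu)^{-1})$. Modulo $t$ the new entry is conjugate to $\mu^{-1}$, so $(\cS_w,t)$ is a seed for every $w$. We can therefore compute a 2-knot $K_w$ in the standard $S^4$ whose group is the group $G_w$ of \eqref{e:Gw}.

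If $\<w,\mu\>$ is free of rank $2$, then $G_w$ is not cyclic and $K_w$ is knotted. If $w=1$ in $|\cS|$, then the new circle in $Y\#(S^1\times S^3)$ is isotopic to $\mu^{-1}$, so surgery along it gives $S^1\times S^3$. There $t$ is isotopic to $S^1\times\{\mathrm{pt}\}$, so $K_w$ bounds a smooth 3-ball and is trivial.
\qed

\section{Many Commutators from One Relator}

In this section we describe a supply of groups that embed in seed groups. Let
\[
\Lambda_0=\<c,\sigma\mid c^{105}=1,\ [c^{15},\sigma]=1,\ (c^5,\sigma)\text{ is a trefoil pair}\>.
\]
Choose positive divisors $d_1,\dots,d_n$ of $105$, a subset $J\subseteq\{1,\dots,n\}$, and for each $j\in J$ a word $W_j$ in $c,\sigma,t_1,\dots,t_n$. Put
\begin{equation}\label{e:Lambda}
\Lambda=\big\<\Lambda_0,t_1,\dots,t_n\ \big|\ [t_j,c^{d_j}]\ \ (1\le j\le n),\quad [t_j,W_j^{-1}cW_j]\ \ (j\in J)\big\>.
\end{equation}
Let $\Lambda^+$ be the kernel of the map $\Lambda\to\Z/105$ that sends $c$ to $1$ and the other generators to $0$.

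\begin{theorem}\label{t:embed}
For every $\Lambda$ of the form \eqref{e:Lambda} there is a seed $(\cS,\mu)$ such that $|\cS|$ contains the free product $\Lambda^+*\<\mu\>$.
\end{theorem}

We must show that the relations of $\Lambda$ follow from those of the seed, and also that nothing collapses. We prepare for the second task first.

\subsection{Adjoining trefoil pairs}

\begin{lemma}\label{l:adjoin}
Let $D$ be a group, $E\le D$ a subgroup, and $\epsilon\colon E\to\{\pm1\}$ a homomorphism. Let $h\in\ker\epsilon$, and let $\zeta\in D\smallsetminus E$ have prime order $p\ge7$. Suppose that $\zeta^x=\zeta^{\epsilon(x)}$ and $h^x=h^{\epsilon(x)}$ for all $x\in E$. Then some overgroup of $D$ contains an element $\tau$ such that:
\begin{enumerate}
\item $(\zeta,\tau)$ is a trefoil pair with longitude $h\zeta^{-6}$;
\item $\ker\epsilon$ centralises $\tau$, and the other elements of $E$ invert $\zeta^\tau$.
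\end{enumerate}
\end{lemma}

\begin{proof}
Let $T=\<m,b\mid mbm=bmb,\ m^p=1\>$. Abelianising shows that $m$ has order $p$. We claim that the central element $\eta=(mbm)^2$ has infinite order.

With $x=mbm$ and $y=mb$ we have $T=\<x,y\mid x^2=y^3,\ (y^{-1}x)^p=1\>$ and $\eta=x^2$. Take the corresponding generators of the $(2,3,p)$ triangle group in $\mathrm{PSL}_2(\mathbb R)$ and lift them to elements $\tilde x,\tilde y$ of the universal covering group. This group is torsion-free and has infinite cyclic centre $\<\kappa\>$. So
\[
\tilde x^2=\kappa^i,\qquad \tilde y^3=\kappa^j,\qquad(\tilde y^{-1}\tilde x)^p=\kappa^k
\]
with $i$ odd. Enlarge the centre to $\{\kappa^\theta:\theta\in\mathbb R\}$ by forming a central product with $\mathbb R$. For $\theta=i/2-j/3-k/p$, the assignment $x\mapsto\tilde x\kappa^{3\theta-i/2}$, $y\mapsto\tilde y\kappa^{2\theta-j/3}$ defines a homomorphism on $T$ that sends $\eta$ to $\kappa^{6\theta}$. Since $i$ and $p$ are odd, $\theta\ne0$. This proves the claim.

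The automorphism of $T$ that inverts $m$ and $b$ also inverts $\eta$. Let $E$ act on $T$ through $\epsilon$ and this automorphism. In $T\rtimes E$ the cyclic subgroup $\<\eta h^{-1}\>$ is normal, and by the claim it meets $\<m\>\rtimes E$ trivially. So the quotient $U=(T\rtimes E)/\<\eta h^{-1}\>$ contains $\<m\>\rtimes E\cong\<\zeta,E\>$. Amalgamate $D$ and $U$ along this subgroup, identifying $\zeta$ with $m$, and put $\tau=m^{-2}bm$.
\end{proof}

\subsection{The relator}

\begin{prop}\label{p:relator}
Let $B$ be a group with a homomorphism $\deg\colon B\to\Z$, and let $a,V\in B$ satisfy $\deg a=1$, $\deg V=0$ and $[a^N,V]=1$. Let $p\ge7$ be a prime not dividing $N$, and let $e=2k+1$ be congruent to $-6$ modulo $p$. Form $\Gamma$ from $B$ by adding generators $\tau,s$, subject to the conditions that $(a,\tau)$ is a trefoil pair, that $[a^p,\tau]=s^2=1$, and that
\begin{equation}\label{e:relator}
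as=usu^{-1},\qquad\text{where } u=a^{-k}V\tau V^{-1}.
\end{equation}
\begin{enumerate}
\item In $\Gamma$, the element $(a^e)^V$ commutes with $a$.
\item Let $\psi\colon B\to\Omega$ be a homomorphism with $\psi([a^e,V])=1$. Then there is a homomorphism $\Psi$ from $\Gamma$ to an overgroup of $\Omega$ that agrees with $\psi$ on $\ker(\deg)$ and satisfies $\Psi(s)\notin\Omega$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) By \eqref{e:relator} we have $(as)^2=1$, so $s$ inverts $a$. Given this, $a^k(as)a^{-k}=a^es$, and \eqref{e:relator} is equivalent to
\begin{equation}\label{e:conj}
\tau r\tau^{-1}=(a^e)^V\,r,\qquad\text{where } r=s^V.
\end{equation}
Choose $z=a^i$ with $i\equiv0\pmod N$ and $i\equiv1\pmod p$. By Lemma \ref{l:pairs}(1), $(z,\tau)$ is a trefoil pair with longitude $\lambda(a,\tau)$. Since $V$ commutes with $z$, both $r$ and $(a^e)^Vr$ invert $z$. By \eqref{e:conj}, $r$ therefore inverts $z^\tau$ as well. Lemma \ref{l:pairs}(3) gives
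\[
(a^e)^V=\tau r\tau^{-1}r=\lambda(a,\tau),
\]
and this element commutes with $a$.

(2) Put $a_0=\psi(a)$ and $v=\psi(V)$. Form
\[
D_0=\Omega*_{\<a_0\>}\big(\<a_0\>\rtimes\<s\>\big),
\]
where $s$ has order $2$ and inverts $a_0$. Let $\epsilon\colon D_0\to\{\pm1\}$ kill $\Omega$ and send $s$ to $-1$. Let $D=\<\zeta\>\rtimes D_0$, where $\zeta$ has order $p$ and $D_0$ acts through $\epsilon$.

Put $r=s^v$, $E=\<a_0,r\>\le D_0$ and $h=a_0^e$. Since $v$ commutes with $h$, the involution $r$ inverts $h$. So Lemma \ref{l:adjoin} applies and provides an element $\tau$.

Define $\Psi(x)=\psi(x)\zeta^{\deg x}$ for $x\in B$, and send $s,\tau$ to the elements of the same names. Then $\Psi(V)=v$, and $\Psi(a)=a_0\zeta$ is inverted by $s$. Since $a_0$ commutes with $\zeta$ and $\tau$, the pair $(a_0\zeta,\tau)$ is a trefoil pair and $(a_0\zeta)^p$ commutes with $\tau$. Finally, by Lemma \ref{l:pairs}(3) and the congruence on $e$,
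\[
\tau r\tau^{-1}r=h\zeta^{-6}=(a_0\zeta)^e=\big((a_0\zeta)^e\big)^v .
\]
This is \eqref{e:conj}, so $\Psi$ is well defined on $\Gamma$.
\end{proof}

\subsection{Proof of Theorem \ref{t:embed}}
Choose distinct primes $p_0,\dots,p_n>7$ and put $N=105\,p_1\cdots p_n$. Choose an odd integer $e$ with
\[
e\equiv1\pmod{105},\qquad e\equiv0\pmod{p_1\cdots p_n},\qquad e\equiv-6\pmod{p_0}.
\]

\smallskip\noindent\emph{Step 1: the seed.}
Let $B$ be the quotient of $\<a\>*\cT_3*\cT_{p_1}*\cdots*\cT_{p_n}$ in which the meridian of $\cT_3$ is set equal to $a^5$ and that of $\cT_{p_j}$ to $a^{d_j}$. Thus $B$ has generators $a,\sigma,\tau_1,\dots,\tau_n$. Its relations say that $(a^5,\sigma)$ and the $(a^{d_j},\tau_j)$ are trefoil pairs, and that
\[
[a^{15},\sigma]=1,\qquad[a^{d_jp_j},\tau_j]=1.
\]
In particular $a^N$ is central. Let $\deg\colon B\to\Z$ send $a$ to $1$ and the other generators to $0$.

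Put $\lambda_j=\lambda(a^{d_j},\tau_j)$. Let $U_j\in B$ be obtained from $W_j$ by substituting $a^e$ for $c$ and $\lambda_i$ for each $t_i$. Define
\[
V_j=U_j\tau_jU_j^{-1},\qquad V=\prod_{j\in J}V_j,
\]
with the factors in increasing order. Let $\Gamma$ be the group of Proposition \ref{p:relator} for these data and $p=p_0$.

Take a further copy $H$ of $\cT_3$, with meridian $\mu$, and let $s$ be its central involution. We work over
\[
H*\<a\>*\cT_3*\cT_{p_0}*\cT_{p_1}*\cdots*\cT_{p_n},
\]
which has $n+4$ factors. The presentation $\cS$ has $n+3$ entries. Of these, $n+2$ equate the meridians of the last $n+2$ factors with $a^5,a,a^{d_1},\dots,a^{d_n}$. The remaining entry is $usu^{-1}sa^{-1}$, which expresses \eqref{e:relator}.

The normal closure of $\mu$ contains $s$. So in $(\cS,\mu)$ we may replace the entry $usu^{-1}sa^{-1}$ by $a$, and then each of the other entries of $\cS$ by the corresponding meridian. Hence $(\cS,\mu)$ is a seed. Its group is the quotient of $H*\Gamma$ that identifies the two elements called $s$.

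\smallskip\noindent\emph{Step 2: the relations of $\Lambda$ hold.}
Let $\bar B$ be the quotient of $B$ by the relation $[(a^e)^V,a]=1$. By Proposition \ref{p:relator}(1), the map $B\to\Gamma$ factors through $\bar B$.

For $1\le j\le n$ let $z_j$ be a power of $a$ whose exponent is congruent to $d_j$ modulo $p_j$ and to $0$ modulo $N/p_j$. This exponent is congruent to $d_j$ modulo $d_jp_j$, so $(z_j,\tau_j)$ is a trefoil pair with longitude $\lambda_j$. The element $z_j$ commutes with $a$, with $\sigma$, with $\tau_i$ for $i\ne j$, and with every $\lambda_i$, including $\lambda_j$. It therefore commutes with every $U_i$, and with $V_i$ for $i\ne j$.

We claim that in $\bar B$, for each $j\in J$, the element $\tau_j$ commutes with $x_j=(a^e)^{U_j}$. Equivalently, $V_j$ commutes with $a^e$. Assume this for the indices less than $j$. Then $(a^e)^V$ is the conjugate of $(a^e)^{V_j}$ by $\prod_{i>j}V_i$. Both $(a^e)^V$ and this product commute with $z_j$, so $(a^e)^{V_j}$ does too. Conjugating by $U_j$, we find that $x_j^{\tau_j}$ commutes with $z_j$. So does $x_j$, and Lemma \ref{l:pairs}(2) proves the claim.

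It follows that $x_j$ commutes with $\lambda_j\in\<z_j,\tau_j\>$. Also $\lambda_j$ commutes with $a^{d_j}$. Using the congruences on $e$ and Lemma \ref{l:pairs}(1) for the relations of $\Lambda_0$, we obtain a homomorphism
\[
\phi\colon\Lambda\to\bar B/\<a^N\>,\qquad c\mapsto a^e,\quad\sigma\mapsto\sigma,\quad t_j\mapsto\lambda_j .
\]
The kernel $K$ of $\deg\colon\bar B\to\Z$ maps isomorphically onto the kernel of the induced map $\bar B/\<a^N\>\to\Z/N$. The latter contains $\phi(\Lambda^+)$, because $N$ divides $105e$. So $\phi$ induces homomorphisms $\Lambda^+\to K\to\Gamma$.

\smallskip\noindent\emph{Step 3: nothing collapses.}
Start with $\Lambda\times\<\zeta_1\>\times\cdots\times\<\zeta_n\>$, where $\zeta_j$ has order $p_j$. Let $E_j$ be the subgroup generated by $t_j$, by $c^{d_j}$, by the $\zeta_i$ with $i\ne j$, and by $W_j^{-1}cW_j$ if $j\in J$. It centralises $t_j$ and $\zeta_j$, and it does not contain $\zeta_j$. Apply Lemma \ref{l:adjoin} for $j=1,\dots,n$ in turn, with $\epsilon$ trivial and $h=t_j$. We obtain an overgroup $\Omega$ containing trefoil pairs $(\zeta_j,\tau_j)$ with longitudes $t_j\zeta_j^{-6}$, such that $E_j$ centralises $\tau_j$.

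Choose $d_j'$ with $d_jd_j'\equiv1\pmod{p_j}$ and put $a_0=c\prod_j\zeta_j^{d_j'}$. Then $a_0^{d_j}\in\zeta_jE_j$, and the $\zeta_j$ commute with $c$ and $\sigma$. By Lemma \ref{l:pairs}(1), the assignment $a\mapsto a_0$, $\sigma\mapsto\sigma$, $\tau_j\mapsto\tau_j$ defines a homomorphism $\psi\colon B\to\Omega$, and
\[
\psi(a^N)=1,\qquad\psi(a^e)=c,\qquad\psi(\lambda_j)=t_j\zeta_j^{-6}.
\]
Thus $\psi(U_j)$ differs from $W_j$ by an element of $\<\zeta_1,\dots,\zeta_n\>$. Hence $\psi(x_j)=W_j^{-1}cW_j$ commutes with $\tau_j$, and so $\psi(V)$ commutes with $\psi(a^e)$.

In particular $\psi$ factors through $\bar B/\<a^N\>$. The composite $\psi\phi$ takes values in $\Lambda\times\<\zeta_1,\dots,\zeta_n\>$, and its projection to $\Lambda$ is the identity. So $\psi\phi$ is injective.

By Proposition \ref{p:relator}(2), the map $\Lambda^+\to\Gamma$ is injective and its image does not contain $s$. In particular $s\ne1$ in $\Gamma$, so $|\cS|$ is the amalgamated free product $H*_{\<s\>}\Gamma$. The subgroups $\<\mu\>\le H$ and $\Lambda^+\le\Gamma$ meet $\<s\>$ trivially, and therefore generate their free product.
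\qed

\section{A Seed Group with Unsolvable Word Problem}

It remains to find a group of the form \eqref{e:Lambda} with unsolvable word problem. We shall make a stable letter centralise a subgroup with unsolvable membership problem. Each letter in \eqref{e:Lambda} is only required to commute with two elements, so the subgroup has to be built up one generator at a time.

\subsection{Centralising extensions}
For $E\le X$ write $X[E]=\<X,t\mid[t,E]=1\>$. We need two consequences of Britton's Lemma.
\begin{enumerate}
\item[(B1)] If $X'\le X$, then the subgroup $\<X',t\>$ is $X'[X'\cap E]$.
\item[(B2)] If $L,P\le X$ both contain $E$, then $\<L,P^t\>\cap X=L$.
\end{enumerate}
For (B2), write an element as $l_0q_1^tl_1\cdots q_k^tl_k$, with $l_i\in L$, $q_i\in P$ and $k$ minimal. No $q_i$ lies in $E$, and neither does any $l_i$ with $0<i<k$. So the element lies in $X$ only if $k=0$.

Call a group \emph{admissible} if it is obtained from $\Lambda_0$ by finitely many extensions $X\subset X[E]$, in each of which $E$ is conjugate to a subgroup $\<c^d\>$ or $\<c^d,W^{-1}cW\>$ with $d\mid105$ and $W\in X$. After replacing the stable letters by conjugates, an admissible group has the form \eqref{e:Lambda}.

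Put
\[
\alpha=c^{35},\qquad\beta=c^{21},\qquad\gamma=c^{15},\qquad g=\sigma^2 .
\]
The group $\Lambda_0$ is the amalgamated free product of $\<c\>$ and $Q_8\rtimes\<c^5\>$ along $\<c^5\>=\<\alpha,\gamma\>$. The four elements above have orders $3,5,7,2$, and $g$ commutes with $c^5$. Hence
\begin{equation}\label{e:base}
\<c,g\>=\big(\<\beta\>*\<g\>\big)\times\<\alpha\>\times\<\gamma\>.
\end{equation}
Since $\alpha=c^5\gamma^2$, the pair $(\alpha,\sigma)$ is a trefoil pair. In particular $\sigma\in\<\alpha,\alpha^\sigma\>$.

\begin{lemma}\label{l:chain}
Let $X$ be admissible and let $v,v_1,\dots,v_k\in X$ commute with $\alpha$. Suppose that
\[
L=\<\alpha,\beta^{v_1},\dots,\beta^{v_k}\>\quad\text{is contained in}\quad P=\<\sigma,c^v\>.
\]
Then there are an admissible group $X'\ge X$ and an element $t\in X'$ such that $\<X,t\>$ is $X[L]$, with stable letter $t$.
\end{lemma}

\begin{proof}
We use induction on $k$. If $k=0$ then $L=\<c^{35}\>$ and $X[L]$ is itself admissible.

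Let $k>0$, and let $X'$ and $t$ be given by the lemma for the subgroup $L^-=\<\alpha,\beta^{v_1},\dots,\beta^{v_{k-1}}\>$. The element $f=tv_k^{-1}$ commutes with $\alpha$. Put $W=v\sigma f$ and consider
\[
E_0=\<c^7,\,W^{-1}cW\>=\<\alpha,\beta,\,W^{-1}cW\>.
\]
This subgroup contains $\alpha=\alpha^f$ and $\alpha^W=(\alpha^\sigma)^f$, so it contains $\sigma^f$. Since $W=vf\cdot\sigma^f$, it follows that
\[
E_0=\<\alpha,\beta,\sigma^f,c^{vf}\>=\<\beta,P^f\>.
\]
Let $E=E_0^{v_k}=\<\beta^{v_k},P^t\>$. As $P^t$ contains $(L^-)^t=L^-$, we have $E=\<L,P^t\>$. By (B2), applied in $\<X,t\>=X[L^-]$, we have $E\cap X=L$. The group $X'[E]$ is admissible, and by (B1) its stable letter has the required property.
\end{proof}

\subsection{A direct product}
We next arrange for $\beta$ to act diagonally on two commuting subgroups.

\begin{lemma}\label{l:product}
There are an admissible group $X$, an element $v\in X$ commuting with $\alpha$, and a subgroup $R\le\<\sigma,c^v\>$ that contains $\beta$ and centralises $\alpha$, with the following property. The group $R$ embeds in $R_1\times R_2$, where
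\[
R_1=\<\beta\>*\Z/5,\qquad R_2=\<\beta\>*\Z/7,
\]
so that $\beta\mapsto(\beta,\beta)$ and the image contains $F_1\times F_2$. Here $F_i$ is the kernel of the retraction $R_i\to\<\beta\>$ that kills the second factor.
\end{lemma}

\begin{proof}
By \eqref{e:base} we may take $R_1=\<\beta\>*\<\beta^g\>\le\Lambda_0$. Then $F_1$ is generated by the five elements $\beta^{g\beta^i}$. Apply Lemma \ref{l:chain} to $\Lambda_0$, with $v=1$ and $L=\<\alpha\>\times F_1$. We obtain an admissible group $X$ and an element $t$. By (B1), the subgroup $\<R_1,\gamma,t\>$ is $(R_1\times\<\gamma\>)[F_1]$. It has two quotient maps
\[
\pi\colon\<R_1,\gamma,t\>\to R_1,\qquad\pi'\colon\<R_1,\gamma,t\>\to(\<\beta\>\times\<\gamma\>)*\<t\>,
\]
where $\pi$ kills $\gamma$ and $t$, and $\pi'$ kills $F_1$.

The images of $\beta$ and $\gamma^t$ under $\pi'$ generate their free product. So $R_2=\<\beta,\gamma^t\>$ is $\<\beta\>*\Z/7$, and $\pi'$ is injective on it. The element $\gamma^t$ centralises $F_1$, and $\beta$ normalises $F_1$. Hence $F_2$ centralises $F_1$.

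Put $R=\<R_1,R_2\>$. Each element of $R$ has the form $f_1f_2\beta^i$ with $f_1\in F_1$ and $f_2\in F_2$, and $(\pi,\pi')$ sends it to $(f_1\beta^i,f_2\beta^i)$. This is the required embedding.

The generators $\beta,\beta^g,\gamma^t$ of $R$ commute with $\alpha$, and so does $v=gt$. The group $\<\sigma,c^v\>$ contains $g$, $\beta^v=\beta^g$ and $\gamma^v=\gamma^t$. So it contains $R$.
\end{proof}

\subsection{Encoding a word problem}
The next lemma is Mihailova's fibre product construction \cite{Mi}, arranged so that all the generators are conjugate to $\beta$.

\begin{lemma}\label{l:fibre}
There are a subgroup $L_0\le R$, generated by finitely many $R$-conjugates of $\beta$, and a computable sequence of words $\xi_n$ in the generators of $R$, such that $\{n:\xi_n\in L_0\}$ is not recursive.
\end{lemma}

\begin{proof}
Let $M=\<f_1,\dots,f_k\mid\rho_1,\dots,\rho_l\>$ have unsolvable word problem \cite[IV.7]{LS}. Replacing $M$ by $M\times\Z$ and changing generators, we may assume that each $f_i$ has infinite order. Let $\Phi$ be the free product of $2k+1$ cyclic groups of order $5$, with generators $x_0,\dots,x_{2k}$. Regard words in the $f_i$ as elements of $\Phi$ by setting $f_i=x_{2i-1}x_{2i}$, and let $Q$ be the normal closure of the $\rho_j$ in $\Phi$.

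Then $\Phi/Q=\<x_0\>*M'$, where $M'$ is obtained from $M$ by amalgamating a copy of $\Z/5*\Z/5$ along each $\<f_i\>$. Let $\omega$ be a word in the $f_i$. If $\omega\ne1$ in $M$, then $[\omega,x_0]\notin Q$. If $\omega=1$ in $M$, then $[\omega,x_0]\in[Q,\Phi]$.

Let $L_0\le\Phi\times\Phi$ be generated by the pairs $(x_i,x_i)$ and $(x_i^{\rho_j},x_i)$. The subgroup $[Q,\Phi]$ is the normal closure of the commutators $[x_i,\rho_j]$. So the two coordinates of each element of $L_0$ agree modulo $[Q,\Phi]$. Conversely $L_0$ contains the diagonal and the pairs $([x_i,\rho_j],1)$, hence all of $[Q,\Phi]\times1$. Therefore
\[
([\omega,x_0],1)\in L_0\iff\omega=1\text{ in }M.
\]

Each $R_i$ contains two conjugates of $\beta$ that generate their free product. In a free product $\<y\>*\<y'\>$ of two groups of order $5$, the five conjugates of $y$ by powers of $y'$ again generate their free product. Repeating this, we embed $\Phi$ in $R_1$ and in $R_2$ so that each $x_i$ goes to a conjugate of $\beta$. Each generator of $L_0$ then has the form $(\beta^{y_1},\beta^{y_2})$ with $y_i\in F_i$, so it is an $R$-conjugate of $\beta$. Also $([\omega,x_0],1)$ lies in $F_1\times1\le R$. Let $\xi_n$ run through these elements as $\omega$ runs through all words.
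\end{proof}

\subsection{Proof of Theorem \ref{t:seed}}
Take $X$, $v$, $R$ and $L_0$ as above, and put $L=\<\alpha,L_0\>\le\<\sigma,c^v\>$. The group $R$ centralises $\alpha$ and has no element of order $3$, so $L\cap R=L_0$. Lemma \ref{l:chain} gives an admissible group $\Lambda$ containing $X[L]$, with stable letter $t$ say.

Put $w_n=[\xi_n,t]\in\Lambda^+$. If $\xi_n\in L_0$ then $w_n=1$. Otherwise $w_n$ has infinite order, by Britton's Lemma. Theorem \ref{t:embed} provides a seed whose group contains $\Lambda^+*\<\mu\>$. Since $\Lambda^+$ has finite index in $\Lambda$, we can effectively rewrite $w_n$ in a finite generating set of $\Lambda^+$, and then in the generators of the seed. These words have the required properties.
\qed

\section{Taller Towers in the Free Case}

All presentations in this section are ordinary ones. For a word $w$ that is trivial in $|\cQ|$, let $\Area_\cQ(w)$ be the least number of conjugates of relators and their inverses whose product is freely equal to $w$. Put $\Area^*_\cQ(w)=\min_{n\ne0}\Area_\cQ(w^n)$. We use the following form of Bridson's result \cite[Theorem E, Proposition 2.8 and Corollary 3.7]{Br}.

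\begin{theorem}[Bridson]\label{t:bridson}
Let $\cQ=\<\mathcal A\mid\mathcal R\>$ have generators $a_0,\dots,a_n$ and $n$ relators. Suppose that $\<a_0\>$ and $\<a_1\>$ are infinite and meet trivially in $|\cQ|$, and that deleting $a_0$ throughout leaves an AC-trivialisable presentation. If $w=1$ in $|\cQ|$, then
\[
\<\mathcal A,\hat{\mathcal A}\mid\mathcal R,\ \hat{\mathcal R},\ \hat a_1a_0\hat a_1^{-1}w^{-1},\ a_1\hat a_0a_1^{-1}\hat w^{-1}\>
\]
is AC-trivialisable. Every trivialisation has at least $\log(\frac13\Area^*_\cQ(w))$ moves, even if stabilisation and conjugation by arbitrary words are allowed.
\end{theorem}

We work with the same group and the same words as Bridson. The new point is that additional generators can abbreviate the words without reducing their area.

\subsection{The area estimate}
Let $\mathcal B=\<t,x\mid\rho\>$ be the presentation of the Baumslag--Gersten group, where $\rho=bxb^{-1}x^{-2}$ and $b=txt^{-1}$. This group is an HNN extension of $\<x,b\>\cong\mathrm{BS}(1,2)$. For a word $v$ put
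\[
\nu(v)=(tvt^{-1})\,x\,(tvt^{-1})^{-1}.
\]
Let $v_j=\nu^j(x)$, and let $e_0=1$ and $e_{j+1}=2^{e_j}$. Then $e_{j+1}=\Delta(j)$, and $v_j=x^{e_j}$ in $|\mathcal B|$. The following estimate is essentially \cite[Theorem D]{Br}; we give a short proof to fix the indexing.

\begin{lemma}\label{l:area}
For $j\ge1$ we have $\Area^*_{\mathcal B}(xv_jx^{-1}v_j^{-1})\ge e_j$.
\end{lemma}

\begin{proof}
Since $\rho$ is not a proper power, Lyndon's Identity Theorem \cite{Ly} gives a homomorphism $\theta$ from the normal closure of $\rho$ to the additive group of the ring $\Z|\mathcal B|$, with $\theta(y\rho y^{-1})=y$. The area of a word is at least the size of the support of its image under $\theta$.

Put $A_i=\theta(b^ixb^{-i}x^{-2^i})$ and $C_j=\theta(v_jx^{-e_j})$. Then $A_0=C_0=0$, and expanding the definitions gives
\[
A_{i+1}=bA_i+\sum_{0\le l<2^i}x^{2l},\qquad C_{j+1}=(1-x^{e_{j+1}})\,t\,C_j+A_{e_j}.
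\]
By induction, $bA_i$ is supported on elements of $\<x,b\>$ with positive exponent sum in $b$, and $tC_j$ on elements with positive exponent sum in $t$. So for $j\ge1$ the part of $C_j$ supported on $\<x\>$ is $\sum_{0\le l<e_j/2}x^{2l}$.

The image of $(xv_jx^{-1}v_j^{-1})^n$ under $\theta$ is $n(x-1)C_j$. For $n\ne0$ its support contains $1,x,\dots,x^{e_j-1}$.
\end{proof}

\subsection{Proof of Theorem \ref{t:free}}
Write $y_0=x$ and put
\[
\cQ=\<t,x,y_1,\dots,y_{k-1}\mid\rho,\ \ y_i^{-1}\nu^h(y_{i-1})\ \ (1\le i<k)\>,
\]
\[
w=x\,\nu^h(y_{k-1})\,x^{-1}\,\nu^h(y_{k-1})^{-1}.
\]
This is another presentation of $|\mathcal B|$, and $w=1$ in it. Deleting $t$ turns $\rho$ into $x^{-1}$ and each other relator into the product of $y_i^{-1}$ with a conjugate of $x$. The result is AC-trivialisable. So Theorem \ref{t:bridson} applies with $a_0=t$ and $a_1=x$.

The word $\nu^h(y_i)$ has length at most $6\cdot2^h-5$. The balanced presentation we obtain therefore has $2k+2$ generators and length at most $(k+1)(12\cdot2^h-8)+24$.

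The substitution $y_i\mapsto v_{ih}$ fixes $\rho$, makes the other relators freely trivial, and takes $w$ to $xv_{kh}x^{-1}v_{kh}^{-1}$. Hence $\Area^*_\cQ(w)\ge e_{kh}$, by Lemma \ref{l:area}. For $kh\ge3$ we have $\log(e_{kh}/3)>e_{kh-2}-1$. So at least $e_{kh-2}=\Delta(kh-3)$ moves are needed.
\qed

\section{Closing Remarks}

\subsection{The manifolds $\Sigma_n$}
Every $\Sigma_n$ arises by surgery along two circles in $Y\#Y$, for one fixed 4-manifold $Y$ if the framings for the seed are chosen once and for all. Since $\Sigma_n$ is standard whenever it is simply connected, Theorem \ref{t:sphere} also gives the topological unrecognisability theorem of \cite{MV}, without appeal to Freedman's work. We do not claim that $\Sigma_n$ bounds a thickening of a 2-complex, and our argument does not decide whether the homotopy spheres of \cite{MV} are standard.

\subsection{What remains in the free case}
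Is there a recursive bound on the number of moves needed by an AC-trivialisable presentation over a free group? By \cite[Corollary D]{MV}, such a bound would disprove the Andrews--Curtis conjecture.

A proof that there is none cannot follow ours closely. Our construction depends on an involution in the seed group. In the free case, the 2-complex of a seed is a subcomplex of a contractible 2-complex, so according to the recent preprint \cite{Wh} its group is locally indicable, and in particular torsion-free. We do not know whether such a seed can have unsolvable word problem, or even whether the linear height in Theorem \ref{t:free} can be exceeded.

\end{document}
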